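\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ess}{ess}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Cv}{\mathbf{C}_{v_0}}
\newcommand{\kb}{\overline{k}}
\newcommand{\wt}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remas}[theo]{Remarks}

\title[Exact order of linear forms in logarithms]
{The exact order of linear forms in logarithms over
$\overline{\mathbf{Q}}$ on commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
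\subjclass[2020]{11J86 (11J61, 11J89, 14G40)}
\keywords{Linear forms in logarithms, commutative algebraic group,
essential minimum, weighted multiplicity, interpolation determinant}

\begin{document}

\begin{abstract}
Let $G$ be a commutative algebraic group over a number field $k$, let $V$ be
a subspace of its Lie algebra defined over $k$, and let $v_0$ be any place of
$k$. We determine, up to a constant factor in the exponent, how closely the
Galois orbits of a Zariski dense set of algebraic points of given heights can
approach the analytic subgroup $\exp V$. The answer is a minimum over the
algebraic subgroups of $G$. Its term for the zero subgroup is the product of
heights that occurs in the measures of Baker, Philippon--Waldschmidt and
Gaudron. For instance, on a simple abelian variety of dimension $g$, at an
archimedean place, and for $V$ of codimension $t$, the exact order for points
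of height $h$ is $h^{g/t}(\log h)^{1-g/t}$. The proof combines an estimate
for determinants of weighted jets with the theorem of Qu and Yin on the
essential minimum. The degree of the points is not bounded.
\end{abstract}
\maketitle

\section*{Notation and conventions}
{\footnotesize
For $\tau\in\mathbf{N}^g$ we put $|\tau|=\tau_1+\dots+\tau_g$. The Lie
algebra of an algebraic group $G$ is written $t_G$.

\subsubsection*{Norms and absolute values}
Let $v$ be a place of a number field $K$. The absolute value $|\cdot|_v$
extends the usual or a $p$-adic absolute value of $\mathbf{Q}$, and
$\mathbf{C}_v$ is the completion of an algebraic closure of $K_v$. We put
$n_v=[K_v:\mathbf{Q}_v]/[K:\mathbf{Q}]$, so that
$\sum_v n_v\log|\alpha|_v=0$ for $\alpha\in K^\times$. If $v$ is ultrametric,
$\pi_v$ denotes its residue characteristic. For a vector $\mathbf{a}$, the
number $|\mathbf{a}|_v$ is the largest absolute value of a coordinate.

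\subsubsection*{Heights}
The height of a non-zero vector, or of a projective point, is
$h(\mathbf{a})=\sum_v n_v\log|\mathbf{a}|_v$. The height $h(V)$ of a subspace
$V\subseteq K^N$ is that of its Pl\"ucker vector, computed with Hermitian
norms at the archimedean places. We put $h(\{0\})=0$. A subspace and its
orthogonal have the same height.\par}

\section{Introduction}

The purpose of this paper is to find the true dependence on the height of the
point in the theory of linear forms in logarithms, when the point is allowed
to range over $\overline{\mathbf{Q}}$.

Let $G$ be a connected commutative algebraic group of dimension $g$ over a
number field $k$, embedded in a projective space as in \S\,\ref{ss:data}. Let
$V\subset t_G(k)$ be a subspace of codimension $t\ge1$, and let $u$ be a
logarithm, at a place $v_0$ of $k$, of an algebraic point $p$ of height at
most $h$. Suppose that no small multiple of $p$ lies in a proper algebraic
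subgroup. Then the theory bounds $-\log\mathrm{d}(u,V)$ by $h^{g/t}$, up to a
power of $\log h$ and a factor that depends on the other data, among them the
degree of $p$; see \cite{PW1,PW2,HK,G05,DH}. Gaudron \cite{G07} showed, at
every place, that the power of $\log h$ is not needed when $V$ is the Lie
algebra of an algebraic subgroup. He also observed that the bound is optimal
for $V=\{0\}$. On a product of groups, $h^{g/t}$ becomes a product of powers
of the heights of the components of $p$.

Whether this product can be replaced by a sum, that is, whether the exponent
$g/t$ can be replaced by $1$, is the central question about the dependence on
$p$. For rational points on tori, the conjectures of Lang and Waldschmidt
predict that it can (see \cite[Chapters 1 and 14]{W}). We settle the
\emph{absolute} form of the question. In this form the degree of $p$ is free,
and a fixed proportion of the conjugates of $p$ must be close to $\exp V$.
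It is the form in which Liouville's inequality does not involve the degree.

For a connected algebraic subgroup $B$ of $G$, defined over $\kb$, put
\[
r(B)=\dim G/B,\qquad t(B)=\codim_{t_G}(V+t_B),
\]
and let $\kappa=\min\{r(B)/t(B)\;;\;t(B)\ge1\}$. The following statement will
be made more precise, and extended to all places, in \S\,\ref{ss:results}.

\begin{theo}\label{th:intro}
Suppose that $v_0$ is archimedean. Fix a norm on $t_G(\mathbf{C})$ and a
number $0<\eta<1$. Let $\Lambda(h)$ be the supremum of the numbers $\Lambda$
for which the following set is Zariski dense in $G$: the set of points
$p\in G(\kb)$ of height at most $h$ such that a proportion at least $\eta$ of
the conjugates of $p$ over $k$ can be written $\exp u$ with
\[
\|u\|\le1,\qquad \mathrm{d}(u,V)\le e^{-\Lambda}.
\]
Then there is a number $c\ge1$, independent of $h$, such that for all large
$h$
\[
c^{-1}h^{\kappa}(\log h)^{1-\kappa}\le\Lambda(h)
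\le c\,h^{\kappa}(\log h)^{1-\kappa}.
\]
\end{theo}

For a simple abelian variety, $\kappa=g/t$. In general, $\kappa=1$ if and
only if $V$ is tangent to a proper algebraic subgroup. So a bound that is
linear in $h$ holds over $\overline{\mathbf{Q}}$ only when Liouville's
inequality on a quotient of $G$ already gives one.

We should say plainly what is not achieved. We have no bound for the degree
of the points that we produce, and we neither prove nor disprove the
conjectures for points of bounded degree. Nor do we remove the factor
$\log h$ from the known measures for general $V$ when one height is very much
larger than another, as in the irrationality measure of $e^\pi$. The recent
ineffective results \cite{OAI,Ch} concern another parameter: there the point
is fixed and $V$ varies.

\subsection{General data}\label{ss:data}
Let $k$ be a number field and $v_0$ a place of $k$, archimedean or not. Let
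$G_1,\dots,G_n$ be connected commutative algebraic groups over $k$, of
dimensions $g_i\ge1$. Put $G=G_1\times\dots\times G_n$ and $g=\dim G$. Let
$\rho_i=1$ if $G_i$ is linear, and $\rho_i=2$ otherwise. We fix embeddings
$G_i\hookrightarrow\mathbf{P}^{N_i}$ of the kind constructed by Serre
\cite{Se}, defined over $k$, which send the origin to $(1:0:\dots:0)$. The
group $G$ acts on its closure $\overline{G}$ in $\prod_i\mathbf{P}^{N_i}$.

We fix a basis $\mathbf{e}$ of $t_G(k)$ which is a union of bases of the
$t_{G_i}(k)$. It defines coordinates $z$ on $t_G$, the height $h(V)$, the
maximum norm $\|\cdot\|$ on $t_G(\Cv)$ and the associated distance
$\mathrm{d}$. The formal exponential of $G_i$ is given by a system of
projective coordinates
\[
\psi_i=(1,\psi_{i,1},\dots,\psi_{i,N_i}),\qquad
\psi_{i,j}\in k[[z]],\quad\psi_{i,j}(0)=0,
\]
and we write $\psi=(\psi_1,\dots,\psi_n)$. We multiply $\mathbf{e}$ by a
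positive integer so that the following conditions hold.
\begin{itemize}
\item All partial derivatives of the $\psi_{i,j}$ at $0$ belong to
$\mathcal{O}_k$. This can be arranged because the invariant derivations
preserve the coordinate ring of an affine neighbourhood of $0$, which is
finitely generated.
\item If $v_0$ is ultrametric, the coefficients of the $\psi_{i,j}$ are
$v_0$-integral, and $\psi$ is an analytic isomorphism from the polydisc
$\|z\|<1$ onto an open neighbourhood of $0$ in $G$.
\end{itemize}
We write $\exp$ for the exponential map of $G(\Cv)$. In the ultrametric case
it is considered only on this polydisc.

For a subvariety $Z$ of $G$, let $H(Z;\bD)$ be the multihomogeneous Hilbert
function of its closure. Let $\HH(Z;\cdot)$ be $(\dim Z)!$ times the leading
form of the Hilbert polynomial. It is a non-zero form of degree $\dim Z$,
with non-negative integer coefficients, and of degree at most $g_i$ in the
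$i$-th variable. It does not change when $Z$ is translated. We have
$\HH(G;\bx)=\deg G\cdot x_1^{g_1}\cdots x_n^{g_n}$.

Finally we fix a real number $\gamma\ge1$. A \emph{constant} is a real number
$\ge1$ that depends only on $k$, $v_0$, the embedded groups $G_i$, the basis
$\mathbf{e}$ and $\gamma$. In particular it does not depend on $V$. The
letter $c$ without an index denotes a constant, which may change from one
occurrence to the next.

\subsection{Results}\label{ss:results}
Let $V\subset t_G(k)$ be any subspace of codimension $t\ge1$. For a connected
algebraic subgroup $B$ of $G_{\kb}$ and $\bx\in\mathbf{R}_{>0}^n$, put
\[
q_B(\bx)=\frac{\HH(B;\bx)}{\HH(G;\bx)},\qquad
\omega(\bx)=\min_{B\,;\ t(B)\ge1}q_B(\bx)^{1/t(B)}.
\]
The minimum exists, because $\HH(B;\bx)$ takes only finitely many values
below any given bound. Let $\ee\ge e$ and $h_1,\dots,h_n$ be real numbers.
Put $\ell=\log\ee$ and assume that
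\begin{equation}\label{eq:range}
\ell\le h_i\le\ee^{\gamma}\quad(1\le i\le n),\qquad h(V)\le\gamma\ell.
\end{equation}
The quantity that governs the problem is
\begin{equation}\label{eq:U}
U=\ell\cdot\omega(\ell/h_1,\dots,\ell/h_n).
\end{equation}
The subgroup $B=\{0\}$ contributes, up to a constant, the familiar term
\begin{equation}\label{eq:baker}
\ell\,\prod_{i=1}^n(h_i/\ell)^{g_i/t}.
\end{equation}

Let $R_i=h_i^{1/\rho_i}$ if $v_0$ is archimedean, and $R_i=1$ otherwise. For
$\Lambda>0$ define
\[
\mathcal{N}(\Lambda)=\{\exp u\;;\;\|u_i\|\le R_i/\ee\ \ (1\le i\le n),\ \
\mathrm{d}(u,V\otimes\Cv)\le e^{-\Lambda}\}.
\]
For $p=(p_1,\dots,p_n)\in G(\kb)$, let $\pr(p,\Lambda)$ be the proportion of
the $k$-embeddings $\sigma\colon k(p)\to\Cv$ such that
$\sigma p\in\mathcal{N}(\Lambda)$.

Our main result says that approximations of order $U$ exist.

\begin{theo}\label{th:exist}
There is a constant $c_1$ with the following property. Assume
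\eqref{eq:range}. Then, for every $\eta<1$, the points $p\in G(\kb)$ such
that
\[
h(p_i)\le c_1h_i\quad(1\le i\le n)\qquad\text{and}\qquad\pr(p,U)\ge\eta
\]
are Zariski dense in $G$.
\end{theo}

It is matched by a measure that does not depend on the degree of the point.

\begin{theo}\label{th:measure}
Let $0<\eta\le1$. There is a constant $c_2$, which also depends on $\eta$,
with the following property. Assume \eqref{eq:range}, and let $\mathcal{X}$
be the set of points $p\in G(\kb)$ such that
\[
h(p_i)\le h_i\quad(1\le i\le n)\qquad\text{and}\qquad\pr(p,c_2U)\ge\eta.
\]
\begin{enumerate}
\item The set $\mathcal{X}$ is not Zariski dense in $G$.
\item For each $p\in\mathcal{X}$ there are an integer $1\le s\le c_2$ and a
connected algebraic subgroup $B$ such that $sp\in B(\kb)$, $t(B)\ge1$ and
\[
\ell\cdot q_B(\ell/h_1,\dots,\ell/h_n)^{1/t(B)}\le c_2U.
\]
\end{enumerate}
\end{theo}

Multiplying all the $h_i$ by $c_1$ multiplies $U$ by at most $c_1^g$. It also
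preserves \eqref{eq:range} with a larger $\gamma$, and it does not shrink
$\mathcal{N}(\Lambda)$. The two theorems therefore locate the threshold up to
a constant factor, uniformly in $V$, in $\ee$ and in each $h_i$.

\begin{remas}\leavevmode
\begin{enumerate}
\item[1)] In the range \eqref{eq:range} and in bounded degree, the measures
of \cite[Th\'eor\`emes 1.2 and 1.3]{G07} have the order of magnitude
\eqref{eq:baker}. When the minimum in \eqref{eq:U} is attained at $B=\{0\}$,
Theorem~\ref{th:exist} shows that no inequality uniform in the degree, in the
sense of Theorem~\ref{th:measure}, can improve on them by more than a
constant. This includes the power of $\log h$ gained by taking $\ee$ of the
order of $\sqrt h$.\footnote{This choice turns the quantity $U_0$ of
\cite{G07} into $h^{g/t}(\log h)^{1-g/t}$. In the estimate displayed after
Th\'eor\`eme~1.2 there, the first factor $\log\ee$ of $U_0$ appears to have
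been omitted.}
\item[2)] For points of bounded degree, bounds of the order \eqref{eq:baker}
in this range go back to Philippon and Waldschmidt \cite{PW1,PW2}.
Theorem~\ref{th:measure} adds the independence of the degree and the minimum
over $B$, both of which are needed to match Theorem~\ref{th:exist}.
\item[3)] Let $E$ be an elliptic curve, $G=E^n$ and
$V=\{\sum\beta_iz_i=0\}$, where the $\beta_i$ are linearly independent over
$\operatorname{End}E_{\kb}$. Only $B=\{0\}$ has $t(B)\ge1$, so that
$U\asymp h_1\cdots h_n/\ell^{n-1}$. For the graph of the exponential function
in $\mathbb{G}_{\mathrm a}\times\mathbb{G}_{\mathrm m}$ we find
$U\asymp h_1h_2/\ell$.
\item[4)] Here is an example in the rational case. Let $G=E^2$ and
$V=\{b_1z_1=b_2z_2\}$, with coprime integers $b_1,b_2$. Then
\[
U\asymp\min\{h_1h_2/\ell,\ b_1^2h_1+b_2^2h_2\}.
\]
The first term is the bound from Baker's method and the second is
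Liouville's. The smaller of the two is the truth.
\end{enumerate}
\end{remas}

\section{Some words on the proofs of Theorems~\ref{th:exist}
and~\ref{th:measure}}

Consider $G=\mathbb{G}_{\mathrm a}\times\mathbb{G}_{\mathrm m}$ and the graph
of $e^z$. Evaluating the Taylor polynomial of degree $w$ at roots of unity
gives points of height about $w\log w$. All their conjugates lie within about
$e^{-w\log w}$ of the graph. This is linear in the height, whereas
Theorem~\ref{th:intro} asserts $h^2/\log h$.

We do not construct the better points, but obtain them by duality. A
transcendence proof excludes points by means of a polynomial of moderate
height which is very small near $\exp V$. A theorem of Qu and Yin \cite{QY},
which extends one of Balla\"y \cite{Ba}, implies the converse: if the points
are not Zariski dense, then such a polynomial exists. So it is enough to show
that no polynomial does better than the usual auxiliary one. This is an
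inequality of Bernstein--Walsh type, for a thin neighbourhood of $\exp V$.
For the graph of $e^z$ itself, a sharp inequality of this type is due to
Coman and Poletsky \cite{CP}.

The multiples of one small polynomial fill a fixed proportion of the space of
polynomials of twice its degree. They therefore make an interpolation
determinant, in the sense of Laurent \cite{La}, small. We take the
determinant of Taylor coefficients at the origin. It is an algebraic number,
and the product formula bounds it from below.

The difficulty is that the degree of the polynomial is not under our control,
and Taylor coefficients of order $T$ have denominators of size $T!$. We give
weight $1$ to the directions of $V$ and a weight $w$ to the others, and we
choose a non-zero determinant of least total weight. This determinant does
not change when the exponential is truncated at order $w$. So the
denominators cost $\log w$ for each unit of weight, rather than $\log T$.

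This step adapts the observation that a first non-zero jet can be computed in
integral coordinates. That observation goes back to Chudnovsky, and it is
central in \cite{DH,G05,G07} and in Bost's theory of sizes \cite{Bo}.
Weighted jets along a logarithmic curve are also used in \cite{OAI}.

The same determinant estimate gives Theorem~\ref{th:measure}. There we follow
Philippon and Waldschmidt \cite{PW1} in using an extremal subgroup to bound
the rank of a linear system. We follow Gaudron \cite{G07} in bounding the
height of this system through its leading minors.

\section{Preparations}

\subsection{Additional data}\label{ss:additional}
Let $E_{\bD}$ be the space of multihomogeneous polynomials of multidegree
$\bD=(D_1,\dots,D_n)$, modulo those that vanish on $G$. We always take
$D_i\ge1$. The field of coefficients will be clear from the context. We need
three standard facts.

\subsubsection*{Integral coordinates}
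Let $\mathbf{E}=(E_1,\dots,E_g)$ consist of $k$-linear combinations of the
$\psi_{i,j}$ such that $\mathbf{E}(z)=z+{}$terms of degree $\ge2$. Then
$\psi=\Psi\circ\mathbf{E}$, where $\Psi$ is a system of algebraic power
series. By Eisenstein's theorem there is an integer $m\ge1$ such that the
coefficients of $\Psi$, and the partial derivatives of $\mathbf{E}$ at $0$,
belong to $\mathcal{O}_k[1/m]$.

\subsubsection*{Addition laws}
There are an integer $\delta\ge1$ and a finite set of \emph{addition laws}
$A=(A_1,\dots,A_n)$ with the following properties. Each $A_i$ is an
$(N_i+1)$-tuple of polynomials over $\mathcal{O}_k$, bihomogeneous of
bidegree $(\delta,\delta)$. For $a,b\in G$, the vector $A_i(a_i,b_i)$ is
either zero or a system of coordinates of $a_i+b_i$. For each $(a,b)$, some
$A$ is \emph{valid} at $(a,b)$, which means that none of these $n$ vectors is
zero.

\subsubsection*{Growth}
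For $a\in G_i(\kb)$ and $j\ge1$ we have
\begin{equation}\label{eq:heights}
h(ja)\le cj^2(1+h(a)).
\end{equation}
If $v_0$ is archimedean, the exponential of $G_i$ has a system of entire
projective coordinates $\Theta_i$ such that
\begin{equation}\label{eq:growth}
\bigl|\log|\Theta_i(z_i)|\bigr|\le c(1+\|z_i\|^{\rho_i}).
\end{equation}
See \cite{Se} and \cite[\S\S\,1.2 and 3.1]{G07}.

\medskip
The function $q_B$ is homogeneous of degree $-r(B)$ and non-increasing in
each variable. Hence
\begin{equation}\label{eq:qlower}
q_B(\bx)\ge\frac1{\deg G}\quad\text{and}\quad
\frac1{\deg G}\le\omega(\bx)\le\prod_ix_i^{-g_i}
\qquad\text{if all }x_i\le1.
\end{equation}

\subsection{Weighted order of vanishing}\label{ss:order}
Let $w\ge1$ be an integer. Take a basis $f_1,\dots,f_g$ of $t_G$ whose first
$g-t$ vectors span $V$, and let $y_1,\dots,y_g$ be the associated
coordinates. The \emph{weight} of $\tau\in\mathbf{N}^g$ is
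\[
\wt\tau=\tau_1+\dots+\tau_{g-t}+w(\tau_{g-t+1}+\dots+\tau_g).
\]
For a formal series $F$ on $t_G$, let $\ord F$ be the least weight of a
monomial $y^\tau$ that occurs in $F$. This is a valuation, and it depends
only on $V$ and $w$. A derivation along a vector of $V$ lowers it by at most
$1$. A derivation along any vector lowers it by at most $w$.

For $a\in G(\kb)$, let $\phi_a(z)$ be a system of formal projective
coordinates of $a+\exp z$ whose $n$ components are non-zero at $z=0$. For
$P\in E_{\bD}$ put $\ord_aP=\ord P(\phi_a(z))$. This number is finite if
$P\ne0$.

Let $A$ be an addition law and $b\in G(\kb)$. We define polynomials
$P_{A,b,\tau}$ of multidegree $\delta\bD$ by
\[
P(A(X,\phi_b(z)))=\sum_\tau P_{A,b,\tau}(X)\,y^\tau.
\]
For $a\in G(\kb)$ we have
\begin{equation}\label{eq:addition}
P(A(\phi_a(z'),\phi_b(z)))=\lambda(z',z)\,P(\phi_{a+b}(z'+z)),
\end{equation}
where $\lambda$ is a formal series, invertible if $A$ is valid at $(a,b)$.
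Two consequences follow:
\begin{gather}
\ord_{a+b}P>T\iff P_{A,b,\tau}(a)=0\ \text{ for all $A$ and all }
\wt\tau\le T,\label{eq:closed}\\
\ord_aP_{A,b,\tau}\ge\ord_{a+b}P-\wt\tau.\label{eq:drop}
\end{gather}

Let $B$ be a connected algebraic subgroup and $r=r(B)$. We can choose
$a_1,\dots,a_r\in t_G(\kb)$ which form a basis of $t_G/t_B$, and of which the
first $r-t(B)$ lie in $V\otimes\kb$. We call this a \emph{transversal basis}.
For $\tau\in\mathbf{N}^r$, the weight $\wt\tau$ is then computed with weight
$1$ on the first $r-t(B)$ indices and weight $w$ on the last $t(B)$.

\subsection{The rank of a linear system}

\begin{lemm}\label{lem:rank}
For every connected algebraic subgroup $B$ and every $T\ge0$, the codimension
of $\{P\in E_{\bD}\;;\;\ord_0P>T\}$ in $E_{\bD}$ is at most
\[
(T+1)^{r(B)-t(B)}\,(T/w+1)^{t(B)}\,H(B;\delta\bD).
\]
\end{lemm}

\begin{proof}
We may work over $\kb$. Take a transversal basis $(a_j)$ and a law $A$ valid
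at $(0,0)$. Write
\[
P\bigl(A(X,\psi({\textstyle\sum}\,\zeta_ja_j))\bigr)
=\sum_{\tau\in\mathbf{N}^{r(B)}}Q_\tau(X)\,\zeta^\tau.
\]
Require that $Q_\tau$ vanish on $B$ whenever $\wt\tau\le T$. The number of
linear conditions is at most the number in the statement. Suppose that they
hold. By \eqref{eq:addition}, the series $P(\psi(b+\sum\zeta_ja_j))$, in the
variables $b\in t_B$ and $\zeta$, lies in the ideal generated by the
$\zeta^\tau$ with $\wt\tau>T$. Each $\zeta_j$ is a linear form on $t_G$, so
it has order at least $1$. The last $t(B)$ of them vanish on $V$, so they
have order $w$. Hence $\ord_0P>T$.
\end{proof}

\subsection{Multiplicity lemma}
The next lemma is a weighted form of Philippon's zero estimate \cite{Ph86}.
General staircases of derivations are treated in \cite{Ph96}. We include the
proof, which follows his. For a finite set $\Sigma\ni0$, let $\Sigma(j)$ be
the set of sums of $j$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$.

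We use B\'ezout's inequality in the following form
\cite[Proposition 3.3]{Ph86}. Suppose that a closed subscheme of the smooth
variety $G$ is defined by polynomials of multidegree $\bD'$. Let
$Z_1,\dots,Z_s$ be distinct irreducible components of it, all of the same
dimension, and let $l_j$ be its length at the generic point of $Z_j$. Then
$\sum_jl_j\HH(Z_j;\bD')\le\HH(G;\bD')$.

\begin{lemm}\label{lem:zero}
Let $\Sigma\subset G(\kb)$ be a finite set containing $0$, let $T>0$, and let
$P\in E_{\bD}$ be non-zero. Suppose that $\ord_aP>gT$ for all
$a\in\Sigma(g)$. Then there is a connected algebraic subgroup $B\ne G$ such
that
\[
\card\bigl((\Sigma+B)/B\bigr)\cdot q_B(\bD/T)\le g!\,\delta^g\,w^{t(B)}.
\]
\end{lemm}

\begin{proof}
For $0\le j\le g$ let
\[
X_j=\{a\in G\;;\;\ord_{a+s}P>jT\ \text{ for all }s\in\Sigma(j)\}.
\]
These sets are closed by \eqref{eq:closed}. They decrease, they contain $0$,
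and $X_0\ne G$. Hence $\dim X_j=\dim X_{j+1}$ for some $j<g$. Let $Z$ be an
irreducible component of $X_{j+1}$ of this dimension, and let $B$ be the
identity component of its stabilizer. Then $B\ne G$. Put $r=r(B)$.

The set $Y=\{a\in G\;;\;a+Z\subseteq X_j\}$ is a finite union of cosets of
$B$, because $a+Z$ must be a component of $X_j$. By \eqref{eq:closed}, it is
the set of common zeros in $G$ of the polynomials
\begin{equation}\label{eq:equations}
P_{A,b+s,\tau}\qquad(A\text{ an addition law},\ b\in Z(\kb),\
s\in\Sigma(j),\ \wt\tau\le jT).
\end{equation}
Let $a\in\Sigma+B$. Then $a+b+s\in Z+\Sigma(j+1)$, so
$\ord_{a+b+s}P>(j+1)T$. By \eqref{eq:drop}, each polynomial
\eqref{eq:equations} has order greater than $T$ at $a$. In particular every
coset of $B$ in $\Sigma+B$ is a component of $Y$.

Let $(\mathcal{O},\mathfrak{p})$ be the local ring of $G$ at the generic
point of such a coset. Let $I\subset\mathcal{O}$ be the ideal defined by
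\eqref{eq:equations}. Let $\partial_1,\dots,\partial_r$ be the invariant
derivations given by a transversal basis, and choose
$\xi_1,\dots,\xi_r\in\mathfrak{p}$ such that the matrix
$(\partial_i\xi_{i'})$ is the identity modulo $\mathfrak{p}$. List the
$\tau\in\mathbf{N}^r$ of weight at most $T$ as $\tau^1,\dots,\tau^L$, by
increasing value of $|\tau|$. By the Leibniz rule, the sets
\[
J_l=\{f\in\mathcal{O}\;;\;
\partial^{\tau^1}f,\dots,\partial^{\tau^l}f\in\mathfrak{p}\}
\qquad(0\le l\le L)
\]
are ideals. We have $\xi^{\tau^l}\in J_{l-1}\setminus J_l$ and
$I\subseteq J_L$. So the length of $\mathcal{O}/I$ is at least $L$. Comparing
with the volume of a simplex gives $L\ge T^r/(r!\,w^{t(B)})$. B\'ezout's
inequality now yields
\[
\card\bigl((\Sigma+B)/B\bigr)\,\frac{T^r}{r!\,w^{t(B)}}\,
\HH(B;\delta\bD)\le\HH(G;\delta\bD).
\]
The lemma follows by homogeneity.
\end{proof}

\subsection{Siegel's lemma and the essential minimum}
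We use two results from the literature on heights. The first is due to
Bombieri and Vaaler \cite{BV}.

\begin{lemm}\label{lem:siegel}
A subspace $F\subseteq k^N$ of dimension $d\ge1$ has a basis
$\mathbf{a}_1,\dots,\mathbf{a}_d$ such that
\[
\sum_{j=1}^dh(\mathbf{a}_j)\le h(F)
+\frac{d}{2[k:\mathbf{Q}]}\log|\operatorname{disc}k|.
\]
\end{lemm}

Let $\overline{\mathcal{L}}$ be an ample line bundle on $\overline{G}$, with
a continuous adelic metric $(\|\cdot\|'_v)_v$. The metric need not be
semipositive. At an ultrametric place, continuity refers to the Berkovich
space. The \emph{essential minimum} $\ess(\overline{\mathcal{L}})$ is the
infimum of the numbers $\mu$ such that the algebraic points with
$h_{\overline{\mathcal{L}}}\le\mu$ are Zariski dense. Qu and Yin \cite{QY}
prove that an adelic line bundle on an integral projective variety is
pseudo-effective as soon as its essential minimum is non-negative. We need
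the following form of their theorem.

\begin{lemm}\label{lem:QY}
If $\mu<\ess(\overline{\mathcal{L}})$, there are an integer $\nu\ge1$ and a
non-zero section $s\in H^0(\overline{G},\mathcal{L}^{\otimes\nu})$ such that
$\sum_vn_v\log\sup\|s\|'_v\le-\nu\mu$.
\end{lemm}

\begin{proof}
Let $\overline{\mathcal{L}}(a)$ be the bundle obtained by multiplying the
archimedean metrics by $e^{-a}$. This adds $a$ to all heights. Put
$\mu_0=\ess(\overline{\mathcal{L}})$. Then $\overline{\mathcal{L}}(-\mu_0)$
is pseudo-effective, and $\overline{\mathcal{L}}(a)$ is big for large $a$. A
convex combination of the two with positive rational coefficients is big.
Hence $\overline{\mathcal{L}}(-\mu)$ is big, and some power of it has a
non-zero section of norm at most $1$ at every place.
\end{proof}

\section{Proofs of Theorems~\ref{th:exist} and~\ref{th:measure}}

\subsubsection*{Plan of the proof}
We assume \eqref{eq:range} throughout. In \S\S\,\ref{ss:basis}
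and~\ref{ss:det} the weight $w$ is arbitrary, and we prove the estimate that
is common to both theorems. Theorem~\ref{th:exist} is proved in
\S\,\ref{ss:exist} and Theorem~\ref{th:measure} in
\S\S\,\ref{ss:param}--\ref{ss:end}. The two proofs use different values
of $w$.

\subsection{Choice of a basis and of a polydisc}\label{ss:basis}
By Lemma~\ref{lem:siegel}, the space $V$ has a basis $f_1,\dots,f_{g-t}$ of
vectors of height at most $c\ell$. By the finiteness of the class number and
the unit theorem, we can rescale them so that their coordinates lie in
$\mathcal{O}_k$ and $|f_j|_v\le\ee^{c}$ at every archimedean place. We
complete them to a basis of $t_G$ with $t$ vectors of $\mathbf{e}$, and we
use this basis in \S\,\ref{ss:order}. Write
\[
z=\sum_{j=1}^gy_jf_j=z'+z'',\qquad z'=\sum_{j\le g-t}y_jf_j\in V.
\]
There is a constant $c_3$ such that $\varepsilon=\ee^{-c_3}$ has the
following two properties.
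\begin{itemize}
\item If $v$ is archimedean or $v=v_0$, the series $\psi_{i,j}(z)$ converge
and are bounded by $1$ when all $|y_j|_v\le\varepsilon$.
\item On the polydisc
\[
\mathcal{P}=\{z\in t_G(\Cv)\;;\;|y_j|\le\varepsilon\ \ (j\le g-t),\quad
|y_j|\le\varepsilon^w\ \ (j>g-t)\}
\]
we have
\begin{equation}\label{eq:polydisc}
\|z'\|\le\ee^{-3},\qquad\|z''\|\le\ee^{-3w}.
\end{equation}
\end{itemize}

Let $K$ be a finite extension of $k$, let $P\in E_{\bD}$ be non-zero with
coefficients in $K$, and let $v$ be a place of $K$. For a point
$a\in\overline{G}(\mathbf{C}_v)$ with coordinates
$\mathbf{a}=(\mathbf{a}_1,\dots,\mathbf{a}_n)$, put
\[
\|P\|_v(a)=\frac{|P(\mathbf{a})|_v}{\prod_i|\mathbf{a}_i|_v^{D_i}},\qquad
\|P\|_v=\sup_a\|P\|_v(a).
\]
The supremum is the same over $G(\mathbf{C}_v)$ as over
$\overline{G}(\mathbf{C}_v)$. It equals $1$ for almost all $v$. If
$v\mid v_0$, let $\|P\|^*_v$ be the supremum of $\|P\|_v(a)$ over
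$a\in\exp\mathcal{P}$. Otherwise let $\|P\|^*_v=\|P\|_v$. Finally put
\[
\mathsf{h}(P)=\sum_vn_v\log\|P\|_v,\qquad
\mathsf{h}^*(P)=\sum_vn_v\log\|P\|^*_v.
\]
A monomial has norm at most $1$ at every point and every place.

\subsection{Estimates for a determinant of Taylor coefficients}\label{ss:det}
Let $c_\tau(P)$ be the coefficient of $y^\tau$ in $F_P=P(\psi(z))$. For a
place $v$ of $K$ put
\[
\chi_v=\begin{cases}
c_3\ell&\text{if $v$ is archimedean or $v\mid v_0$},\\
(\log\pi_v)/(\pi_v-1)&\text{for the other $v$ with $\pi_v\le w$ or
$\pi_v\mid m$},\\
0&\text{for the remaining $v$}.
\end{cases}
\]
The sum $\chi=\sum_vn_v\chi_v$ does not depend on $K$. By Mertens' estimate,
\begin{equation}\label{eq:chi}
\chi\le c(\ell+\log w).
\end{equation}

\begin{prop}\label{prop:local}
Let $P_1,\dots,P_d\in E_{\bD}$ be non-zero, with coefficients in $K$. Let
$\tau^1,\dots,\tau^d\in\mathbf{N}^g$, and put $W=\sum_j\wt{\tau^j}$ and
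$\Delta=\det(c_{\tau^j}(P_i))$. Suppose that $\det(c_{\sigma^j}(P_i))=0$ for
every family $\sigma^1,\dots,\sigma^d$ with $\sum_j\wt{\sigma^j}<W$. Then
\[
|\Delta|_v\le e^{\chi_vW}\prod_{i=1}^d\|P_i\|^*_v
\]
at every ultrametric place $v$. At an archimedean place the same bound holds
with an extra factor $d!$.
\end{prop}

\begin{proof}
Wherever the $\psi_{i,j}$ converge and are bounded by $1$, the number
$|F_P|_v$ is the norm of $P$ at the point $\psi(z)$.

If $v$ is archimedean or divides $v_0$, we apply Cauchy's inequality on the
polydisc of radii $\varepsilon$ and $\varepsilon^w$. This gives
\begin{equation}\label{eq:cauchy}
|c_\tau(P)|_v\le e^{\chi_v\wt\tau}\|P\|^*_v.
\end{equation}
At any other place, the $\psi_{i,j}$ converge and are bounded by $1$ when all
$|y_j|_v<\pi_v^{-1/(\pi_v-1)}$. Indeed their derivatives at $0$ and the
coordinates of the $f_j$ are integral. Since $|\tau|\le\wt\tau$, inequality
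\eqref{eq:cauchy} also holds when $\pi_v\le w$ or $\pi_v\mid m$. In all these
cases it suffices to expand the determinant.

Now suppose that $v\nmid mv_0$ is ultrametric and that $\pi_v>w$. Let
$\mathbf{E}_w$ be the sum of the terms of $\mathbf{E}$ of degree at most $w$.
Its coefficients are $v$-integral. The series $P\circ\Psi$ converges on the
open unit polydisc and is bounded there by $\|P\|_v$. Its coefficients are
therefore bounded by $\|P\|_v$. The same is then true of the coefficients
$\widetilde{c}_\tau(P)$, with respect to $y$, of
\[
\widetilde{F}_P=P\circ\Psi\circ\mathbf{E}_w.
\]
We have $\widetilde{F}_P=F_P\circ\theta$, where
$\theta=\mathbf{E}^{-1}\circ\mathbf{E}_w$ differs from the identity by terms
of degree at least $w+1$. These terms have weight at least $w+1$, while each
$y_j$ has weight at most $w$. So $y^\sigma\circ\theta-y^\sigma$ has order
greater than $\wt\sigma$. Consequently
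\[
\widetilde{c}_\tau(P)=c_\tau(P)
+\sum_{\wt\sigma<\wt\tau}\beta_{\tau,\sigma}\,c_\sigma(P),
\]
where the numbers $\beta_{\tau,\sigma}$ do not depend on $P$. By
multilinearity and the hypothesis on the minors of smaller weight,
$\det(\widetilde{c}_{\tau^j}(P_i))=\Delta$. Hence
$|\Delta|_v\le\prod_i\|P_i\|_v$.
\end{proof}

\begin{coro}\label{cor:product}
Let $P_1,\dots,P_d\in E_{\bD}$ be linearly independent, with coefficients in
$K$. Suppose that every non-zero linear combination of them has order at most
$T$ at the origin. Then
\[
\sum_{i=1}^d\mathsf{h}^*(P_i)\ge-d\,(\chi T+\log d).
\]
\end{coro}

\begin{proof}
The matrix $(c_\tau(P_i))_{\wt\tau\le T}$ has rank $d$, so there is a
non-zero minor of total weight at most $dT$. Among all non-zero $d\times d$
minors of $(c_\tau(P_i))_{\tau\in\mathbf{N}^g}$, choose one of least total
weight. Apply Proposition~\ref{prop:local} and the product formula to it.
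\end{proof}

\subsection{Existence of approximations}\label{ss:exist}
We prove Theorem~\ref{th:exist}. Put
\[
x_i=\ell/h_i\le1,\qquad w=\lceil\omega(\bx)\rceil.
\]
By \eqref{eq:range} and \eqref{eq:qlower} we have $w\le c\,\omega(\bx)$ and
$\log w\le c\ell$. Hence $\chi\le c\ell$. Moreover
\begin{equation}\label{eq:wq}
w^{t(B)}\le c\,q_B(\bx)\qquad\text{for every connected subgroup }B.
\end{equation}
This follows from the definition of $\omega$ if $t(B)\ge1$, and from
\eqref{eq:qlower} if $t(B)=0$. Fix a number $N\ge\max_i1/x_i$ and put
$D_i=\lceil Nx_i\rceil$, so that $Nx_i\le D_i\le2Nx_i$.

\begin{lemm}\label{lem:order}
For every $\nu\ge1$ and every non-zero $P\in E_{\nu\bD}$ we have
$\ord_0P\le c\nu N$.
\end{lemm}

\begin{proof}
Suppose that $\ord_0P>gT$ with $T>0$. Lemma~\ref{lem:zero}, with
$\Sigma=\{0\}$, gives a subgroup $B$ with $r(B)\ge1$ and
\[
\Bigl(\frac{T}{2\nu N}\Bigr)^{r(B)}q_B(\bx)\le q_B(\nu\bD/T)\le c\,w^{t(B)}.
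\]
By \eqref{eq:wq} it follows that $T\le c\nu N$.
\end{proof}

\begin{prop}\label{prop:BW}
There is a constant $c_4$ such that, for every $\nu\ge1$ and every non-zero
$P\in E_{\nu\bD}$ with coefficients in $k$,
\[
\mathsf{h}^*(P)\ge-c_4\,\ell\,\nu N.
\]
\end{prop}

\begin{proof}
Since $\mathsf{h}^*(P^j)=j\,\mathsf{h}^*(P)$, we may assume that $\nu$ is as
large as we wish. Put $d_1=H(G;\nu\bD)$ and $d_2=H(G;2\nu\bD)$. For large
$\nu$ we have $d_2\le2^{g+1}d_1$ and $\log d_2\le\nu$.

Multiply $P$ by the elements of a monomial basis of $E_{\nu\bD}$. This gives
$d_1$ linearly independent elements of $E_{2\nu\bD}$, each with
$\mathsf{h}^*\le\mathsf{h}^*(P)$. Complete them to a basis of $E_{2\nu\bD}$
with monomials, each of which has $\mathsf{h}^*\le0$. By
Corollary~\ref{cor:product} and Lemma~\ref{lem:order},
\[
d_1\mathsf{h}^*(P)\ge-d_2(c\chi\nu N+\log d_2).
\]
As $\chi\le c\ell$, the result follows.
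\end{proof}

Let $\mathcal{P}'$ be the open polydisc whose radii are twice those of
$\mathcal{P}$. By \eqref{eq:polydisc}, its points satisfy $\|z\|\le1/\ee$ and
$\|z''\|\le\ee^{-w}$. Since $R_i\ge1$ and $\ell w\ge U$, we have
$\exp\mathcal{P}'\subseteq\mathcal{N}(U)$.

Consider the analytic space of $\overline{G}$ over $k_{v_0}$. This is the
Berkovich space if $v_0$ is ultrametric. Otherwise it is
$\overline{G}(\mathbf{C})$, taken modulo complex conjugation if $v_0$ is
real. It is a compact Hausdorff space, in which $\mathcal{P}$ defines a
compact set and $\mathcal{P}'$ an open neighbourhood of that set. Urysohn's
lemma gives a continuous function $\varphi$ on it, with values in $[0,1]$,
which is $0$ on $\exp\mathcal{P}$ and $1$ outside $\exp\mathcal{P}'$.

Let $M>0$. Equip $\mathcal{L}=\mathcal{O}_{\overline{G}}(\bD)$ with the
metrics $\|\cdot\|'_v=\|\cdot\|_v$ for $v\ne v_0$, and
$\|\cdot\|'_{v_0}=e^{-M\varphi}\|\cdot\|_{v_0}$. For $p\in G(\kb)$ we have
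\begin{align}
h_{\overline{\mathcal{L}}}(p)
&=\sum_iD_ih(p_i)+\frac{Mn_{v_0}}{[k(p):k]}\sum_\sigma\varphi(\sigma p)
\notag\\
&\ge\sum_iD_ih(p_i)+Mn_{v_0}\bigl(1-\pr(p,U)\bigr).\label{eq:newheight}
\end{align}

Let $\mu<\ess(\overline{\mathcal{L}})$, and let $s$ and $\nu$ be given by
Lemma~\ref{lem:QY}. After replacing $s$ by a power, we may assume that it is
a polynomial $P\in E_{\nu\bD}$. Since $\varphi$ vanishes on
$\exp\mathcal{P}$, we have $\|P\|^*_v\le\sup\|s\|'_v$ for every $v$. Hence
$\mathsf{h}^*(P)\le-\nu\mu$, and Proposition~\ref{prop:BW} gives
$\mu\le c_4\ell N$. Thus
\[
\ess(\overline{\mathcal{L}})\le c_4\ell N,
\]
whatever the value of $M$.

The points $p\in G(\kb)$ with $h_{\overline{\mathcal{L}}}(p)\le2c_4\ell N$
are therefore Zariski dense. All the terms in \eqref{eq:newheight} are
non-negative, and $D_i\ge N\ell/h_i$. So these points satisfy
\[
h(p_i)\le2c_4h_i,\qquad1-\pr(p,U)\le\frac{2c_4\ell N}{Mn_{v_0}}.
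\]
For $M$ large, the last quantity is at most $1-\eta$. This proves
Theorem~\ref{th:exist} with $c_1=2c_4$.\qed

\subsection{Choice of parameters}\label{ss:param}
We turn to Theorem~\ref{th:measure}. Let $C$ be an integer which is large in
terms of $\eta$ and of the constants. The constants $c$ below depend neither
on $C$ nor on $\eta$. We now put
\[
S=C^{2g},\qquad x_i=\frac{\ell}{C^{4g+1}h_i},\qquad
w=\lceil C\omega(\bx)\rceil.
\]
By \eqref{eq:qlower} and the homogeneity of the $q_B$,
\begin{equation}\label{eq:wbound}
w\le2C\omega(\bx)\le2C^{1+g(4g+1)}\,U/\ell.
\end{equation}
Hence $\log w\le c(\ell+\log C)$, and \eqref{eq:chi} gives
\begin{equation}\label{eq:chiC}
\chi\le c\,\ell\log C.
\end{equation}
Since $U\ge\ell/\deg G$, we can choose $c_2\ge S$, depending only on $C$ and
the constants, such that
\begin{equation}\label{eq:c2}
c_2U\ge3\ell w+\log(gS).
\end{equation}

Finally, let $T$ be an integer which is large in terms of all these data, and
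put $D_i=\lceil Tx_i\rceil$. Then $D_i\le2Tx_i$, so that
\begin{equation}\label{eq:small}
S^2\sum_iD_ih_i\le2n\,\ell T/C.
\end{equation}
None of these choices depends on a point of $\mathcal{X}$.

\subsection{Construction of the auxiliary polynomial}

\begin{prop}\label{prop:aux}
There is a non-zero $P\in E_{\bD}$, with coefficients in $k$, such that
\[
\ord_0P>T\qquad\text{and}\qquad\mathsf{h}(P)\le c\,\ell T\,\frac{\log C}{C}.
\]
\end{prop}

\begin{proof}
Put $H=H(G;\bD)$, and identify $E_{\bD}$ with $k^H$ through a monomial basis.
Let $F$ be the subspace defined by $\ord_0P>T$, and let $d$ be its
codimension. Apply Lemma~\ref{lem:rank} to a subgroup $B$ that realizes the
minimum $\omega(\bx)$. We obtain
\[
\limsup_{T\to\infty}\frac dH\le g!\,\delta^g\,\frac{q_B(\bx)}{w^{t(B)}}
\le\frac{g!\,\delta^g}{C}.
\]
So $d/H\le c/C\le1/2$ for large $T$.

Go through the linear forms $c_\tau$ on $E_{\bD}$ by increasing weight, and
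keep those that are independent of the earlier ones. Let
$c_{\tau^1},\dots,c_{\tau^d}$ be the first $d$ that are kept. They have
weight at most $T$ and they define $F$. No family of $d$ independent forms
$c_\sigma$ has smaller total weight. Therefore Proposition~\ref{prop:local}
applies to $\tau^1,\dots,\tau^d$ and any $d$ monomials of the basis. It
bounds all the Pl\"ucker coordinates of the orthogonal of $F$, and gives
\[
h(F)\le\chi dT+\log d!+\tfrac12\log\tbinom Hd\le d(\chi T+\log H).
\]
By Lemma~\ref{lem:siegel}, the space $F$ contains a non-zero vector
$\mathbf{a}$ with $h(\mathbf{a})\le h(F)/(H-d)+c$. The corresponding
polynomial has $\mathsf{h}(P)\le h(\mathbf{a})+\log H$. Since
$\log H=O(\log T)$, the result follows from \eqref{eq:chiC}.
\end{proof}

We fix this polynomial $P$ from now on.

\subsection{Extrapolation}
Put $M=3gS$ if $v_0$ is archimedean, and $M=1$ otherwise.

\begin{lemm}\label{lem:schwarz}
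Let $a=\exp(u'+u'')$, where $u'\in V\otimes\Cv$, $\|u'_i\|\le MR_i/\ee$ for
all $i$, and $\|u''\|\le\ee^{-w}$. Then
\[
\log\|P\|_{v_0}(a)\le\log\|P\|_{v_0}-\ell T+c\,\ell T/C.
\]
\end{lemm}

\begin{proof}
Put $z(\zeta)=\zeta u'+\zeta^wu''$. Along this curve, each monomial $y^\tau$
vanishes at $\zeta=0$ to order at least $\wt\tau$.

Suppose that $v_0$ is ultrametric. For $|\zeta|<\ee$ we have
$\|z(\zeta)\|<1$. So $P(\psi(z(\zeta)))$ is analytic on this disc and bounded
by $\|P\|_{v_0}$. It vanishes at $0$ to order greater than $T$. Its value at
$1$ is therefore at most $\ee^{-T}\|P\|_{v_0}$ in absolute value.

Suppose that $v_0$ is archimedean. For $|\zeta|\le\ee$ we have
$\|z(\zeta)_i\|\le4gSR_i$. By \eqref{eq:growth} and \eqref{eq:small},
\[
\sum_iD_i\bigl|\log|\Theta_i(z(\zeta)_i)|\bigr|
\le cS^2\sum_iD_ih_i\le c\,\ell T/C.
\]
The entire function $P(\Theta(z(\zeta)))$ vanishes at $0$ to order greater
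than $T$. Schwarz's lemma on the disc of radius $\ee$ gives the result.
\end{proof}

\begin{prop}\label{prop:extra}
Let $p\in\mathcal{X}$ and $0\le j\le gS$. Then $\ord_{jp}P>gT/\sqrt{C}$.
\end{prop}

\begin{proof}
Put $K=k(p)$ and $a=jp$. Let $\mathbf{a}$ be a system of coordinates of $a$
in $K$, and let $A$ be an addition law valid at $(a,0)$. Put
$Q(Y)=P(A(\mathbf{a},Y))\in E_{\delta\bD}$. By \eqref{eq:addition} we have
$\ord_0Q=\ord_aP$. In particular $Q\ne0$. For every place $v$ of $K$ and
every $b\in G(\mathbf{C}_v)$,
\begin{equation}\label{eq:translate}
\|Q\|_v(b)\le\|P\|_v(a+b)\prod_i\bigl(c_v|\mathbf{a}_i|_v^{\delta}\bigr)^{D_i},
\end{equation}
where $c_v$ is a constant at the archimedean places and is $1$ elsewhere.

Call a place $v\mid v_0$ of $K$ \emph{good} if it comes from an embedding
$\sigma$ such that $\sigma p\in\mathcal{N}(c_2U)$. The sum of $n_v$ over the
good places is at least $\eta n_{v_0}$. For such a $\sigma$, write
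$\sigma p=\exp u$ as in the definition of $\mathcal{N}(c_2U)$. Decompose
$u=u'+u''$ with $u'\in V\otimes\Cv$ and $\|u''\|\le e^{-c_2U}$. By
\eqref{eq:c2} we have $\|ju''\|\le\ee^{-3w}$. For $z=z'+z''\in\mathcal{P}$,
it follows from \eqref{eq:polydisc} that
\[
\|ju''+z''\|\le\ee^{-w},\qquad\|(ju'+z')_i\|\le MR_i/\ee.
\]
So Lemma~\ref{lem:schwarz} applies at every point of
$\sigma a+\exp\mathcal{P}$.

We insert this bound in \eqref{eq:translate} at the good places, and the
bound $\|P\|_v$ at the other places. Summing over $v$ gives
\[
\mathsf{h}^*(Q)\le\mathsf{h}(P)+\sum_iD_i\bigl(c+\delta h(jp_i)\bigr)
-\eta n_{v_0}\ell T+c\,\ell T/C.
\]
By \eqref{eq:heights} and \eqref{eq:small}, the sum over $i$ is at most
$c\,\ell T/C$. Using Proposition~\ref{prop:aux}, we get
$\mathsf{h}^*(Q)\le-\frac12\eta n_{v_0}\ell T$ when $C$ is large enough.

On the other hand, Corollary~\ref{cor:product} with $d=1$ gives
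$\mathsf{h}^*(Q)\ge-\chi\ord_0Q$. By \eqref{eq:chiC},
\[
\ord_aP\ge\frac{\eta T}{c\log C}>\frac{gT}{\sqrt C}
\]
when $C$ is large enough.
\end{proof}

\subsection{End of the proof}\label{ss:end}
By Proposition~\ref{prop:extra} with $j=1$, the polynomial $P$ vanishes on
$\mathcal{X}$. It does not vanish on $G$. This proves the first assertion of
Theorem~\ref{th:measure}.

Let $p\in\mathcal{X}$ and $\Sigma=\{jp\;;\;0\le j\le S\}$. We apply
Lemma~\ref{lem:zero} with $T/\sqrt C$ in place of $T$. Since $D_i\le2Tx_i$,
we obtain a subgroup $B$ with $r(B)\ge1$ and
\begin{equation}\label{eq:final}
\card\bigl((\Sigma+B)/B\bigr)\,q_B(\bx)\le c\,C^{r(B)/2}\,w^{t(B)}.
\end{equation}
By \eqref{eq:qlower} and homogeneity, $q_B(\bx)\ge C^{(4g+1)r(B)}/\deg G$.
For large $C$ this excludes $t(B)=0$.

So $t(B)\ge1$, and $w^{t(B)}\le(2C)^gq_B(\bx)$ by \eqref{eq:wbound}. Then
\eqref{eq:final} gives
\[
\card\bigl((\Sigma+B)/B\bigr)\le c\,C^{3g/2}\le S.
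\]
Two of the $S+1$ multiples $jp$ are therefore congruent modulo $B$. Hence
$sp\in B(\kb)$ for some $1\le s\le S\le c_2$.

Finally, $q_B(\ell/h_1,\dots,\ell/h_n)\le q_B(\bx)$. So \eqref{eq:final} and
\eqref{eq:wbound} give the last inequality of the theorem, after enlarging
$c_2$. Enlarging $c_2$ preserves \eqref{eq:c2}. This completes the proof of
Theorem~\ref{th:measure}.\qed

\begin{proof}[Proof of Theorem~\ref{th:intro}]
Take $n=1$ and $\gamma=3$. For fixed $V$ and $h_1\ge\ell$,
\[
U=\ell\min_{t(B)\ge1}\Bigl(\frac{\deg B}{\deg G}\Bigr)^{1/t(B)}
\Bigl(\frac{h_1}{\ell}\Bigr)^{r(B)/t(B)}
\asymp\ell\,(h_1/\ell)^{\kappa},
\]
where the implied factors may depend on $V$. The norm of
Theorem~\ref{th:intro} and the norm of \S\,\ref{ss:data} differ by at most a
factor $a\ge1$. For the lower bound, apply Theorem~\ref{th:exist} with
$h_1=h/c_1$ and $\ee=a\,h_1^{1/\rho_1}$. For the upper bound, apply
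Theorem~\ref{th:measure} with $h_1=h$ and $\ee=h_1^{1/\rho_1}/a$. In both
cases \eqref{eq:range} holds for large $h$, and $\ell\asymp\log h$. The
change of norm alters $\log\mathrm{d}(u,V)$ by at most $\log a$.
\end{proof}

\end{document}
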